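\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheoremstyle{restate}{}{}{\itshape}{}{\bfseries}{~(restated).}{.5em}{\thmnote{#3}}
\theoremstyle{restate}
\newtheorem*{restate}{}

\newcommand{\E}{\mathop{{}\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\corr}{\mathrm{corr}}
\newcommand{\List}{\mathrm{List}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Tight Cell Probe Lower Bounds for Dynamic\\ Range Counting, Parity and Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that dynamic 2D range counting requires query time $\Omega((\lg n/\lg(wt_u))^2)$ in the cell probe model, where $w$ is the cell size and $t_u$ the update time. The bound holds even if only the parity of the count is returned, both times are amortized, and each query may err with probability $1/3$. It matches known data structures, and so the complexity of the problem is $\Theta((\lg n/\lg\lg n)^2)$. The best previous bound, due to Larsen, Weinstein and Yu, was $\Omega(\lg^{3/2}n/\lg^3(wt_u))$. We obtain the same tight bound for range selection, range median and 2D rectangle stabbing, and a corresponding bound for boolean polynomial evaluation.

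These results come from an optimal form of the one-way weak simulation theorem of Larsen, Weinstein and Yu. We replace their polynomial approximation by an exactly unbiased estimator of the query's output. To control its variance, each epoch is charged for the cells it was predicted to change, in addition to those it did change.
\end{abstract}

\section{Introduction}

The cell probe model~\cite{Yao81} charges a data structure for memory accesses and nothing else, so its lower bounds apply to every word-RAM implementation. For dynamic problems, Fredman and Saks~\cite{FS89} proved bounds of $\Omega(\lg n/\lg\lg n)$, and P\v{a}tra\c{s}cu and Demaine~\cite{PD06} reached $\Omega(\lg n)$. Larsen~\cite{Lar12} then proved $\Omega((\lg n/\lg\lg n)^2)$ for \emph{weighted} 2D range counting. His argument needs answers that carry $\Omega(\lg n)$ bits of entropy, and it does not apply to unweighted counting.

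P\v{a}tra\c{s}cu believed that nearly $\lg^2 n$ time is needed even to compute the \emph{parity} of the number of points in a range. This is one of the five open problems recorded in his obituary~\cite{Tho13}. Larsen, Weinstein and Yu~\cite{LWY} proved $\tilde\Omega(\lg^{3/2}n)$ for range parity, which was the first super-logarithmic bound for any boolean problem. Their method was later extended to graph problems~\cite{LY23}.

Recently, Ko~\cite{Ko26a} reached $\Omega((\lg n/\lg\lg n)^2)$ for a boolean problem, the multiphase problem with inner product. He extended this to multiphase disjointness and its many consequences~\cite{Ko26b}, and to amortized, bounded-error data structures~\cite{Ko26c}. In these problems a query is an index into a preprocessed table of long random vectors. The proofs use the fact that the probes of a query reveal little about its vector. A range query has no such hidden description, and~\cite{Ko26a} notes that the quadratic bound for range parity remains open.

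We prove that bound, including the right power of $\lg\lg n$. We do so by strengthening the general simulation theorem of~\cite{LWY} to its optimal form.

\subsection{Techniques}

\paragraph{The simulation of Larsen, Weinstein and Yu~\cite{LWY}.}
The chronogram method~\cite{FS89} splits the updates into $\ell=\Theta(\lg n/\lg(wt_u))$ epochs whose sizes decrease geometrically over time. Each cell is assigned to the last epoch that wrote it. A query making $t_q$ probes then makes only $t=O(t_q/\ell)$ probes to the cells $A$ of a typical epoch.

Suppose that Alice knows all the updates, and Bob knows the query and all the updates outside that epoch. Alice can afford to send the cells of the later epochs. Following the cell sampling method~\cite{PTW10,Lar12}, she also sends a random $p$-fraction of $A$, where $p=(wt_u)^{-O(1)}$. Bob runs the query, using old contents for the cells he has not received. With probability about $p^t$ his run is the true one.

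However, Bob cannot tell when this happens, since an unsampled cell of $A$ looks like an unchanged cell. His wrong runs might cancel the advantage of the right ones. The Peak-to-Average Lemma of~\cite{LWY} recovers an advantage of $\exp(-O(t_q\lg^2(wt_u)/\sqrt{\lg n}))$ over random guessing. That lemma is tight, and it is the source of the exponent $3/2$.

\subsubsection{Our Techniques}

We show that Bob can achieve advantage $p^{O(t)}$, just as if he could recognize the right runs.

\begin{theorem}[Optimal Weak Simulation, informal]\label{thm:sim}
Suppose that a dynamic boolean problem has a data structure with update time $t_u$, expected query time $t_q$ and error probability $1/3$. Then for some large epoch, with $n_i$ updates, a one-way message of $n_i/(wt_u)^{\Theta(1)}$ bits lets Bob answer a random query with advantage
\[
\Omega(1)\cdot\exp\bigl(-O(t_q\lg^2(wt_u)/\lg n)\bigr).
\]
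\end{theorem}

The exponent is optimal up to a constant factor (Appendix~\ref{app:tight}). The Peak-to-Average Lemma looks at the cells of one query in isolation. We get around its tightness by using the bound $|A|\le S$ on the whole memory, and by changing the way cells are assigned to epochs.

\paragraph{Overview of the proof.}
Let $P$ be the set of cells that Bob's run probes and that he has not received. He needs to know whether $P\cap A=\emptyset$. We build an estimator for this event in three steps.

\emph{Estimate.} Alice sends a second $p$-sample $F_1$ of $A$. The product $\prod_{a\in P}(1-\one[a\in F_1]/p)$ has expectation exactly $\one[P\cap A=\emptyset]$. Its second moment, however, can be exponential in $|P|$ when cells tend to change together.

\emph{Predict.} Bob scans all addresses in increasing order. He \emph{lists} an address if, given the samples seen so far, it has probability more than $p^3$ of being in $F_1$. Suppose that he could use the exact factor $1-\one[a\in A]$ at listed addresses. The product would remain unbiased, and every other factor would have conditional second moment at most $1+p$.

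\emph{Cover and charge.} Alice cannot afford to say which listed cells changed. But a list is determined by the samples, so she can name any possible list cheaply. She greedily names a few lists, until their union $H$ leaves only a few cells of $A$ uncovered in \emph{every} possible list. She then reveals the uncovered cells of $A$ in the actual list. The cells of $H$ are treated as if they had changed, so Bob pays a factor $p$ for each one that he probes. This is affordable because $H$ does not depend on the query and is only $(wt_u)^{O(1)}$ times larger than $S$. We can therefore assign all of $A\cup H$ to the epoch, and a query still probes only $O(t_q/\ell)$ cells of a typical epoch.

Inverse-probability weighting is classical~\cite{HT52}, and the use of a short sample to name a large superset is in the spirit of the container method~\cite{KW82}. Ko~\cite{Ko26c} also compensates for the number of sampled cells that a run uses, in his case to preserve the error probability.

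\subsection{Applications: Tight Lower Bounds}

In the following theorems, $t_u$ and $t_q$ are expected amortized times over sequences of at most $n$ operations, $w\ge\lg n$, and each query may err with probability $1/3$. The corresponding bounds in~\cite{LWY} assume worst-case update time and no errors.

\paragraph{Polynomial Evaluation.}
The data structure holds a polynomial of degree at most $n\le 2^{d/4}$ over $GF(2^d)$, initially zero. An update adds a field element to one coefficient. A query asks for the last bit of the value at a given point, under any fixed identification of the field with $\{0,1\}^d$.

\begin{theorem}\label{thm:poly}
If $dwt_u\le n^{0.01}$, then least-bit polynomial evaluation requires $t_q=\Omega(d\lg n/\lg^2(dwt_u))$.
\end{theorem}

When a field element fits in a cell, this improves the bound of~\cite{LWY} by a factor $\sqrt{\lg n}$.

\paragraph{Range Counting, Stabbing, Selection and Median.}
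In \emph{2D range counting}, distinct points of $[n]\times[n]$ are inserted, and a query asks how many of them a given point dominates. In \emph{2D rectangle stabbing}, axis-parallel rectangles are inserted, and a query asks how many contain a given point. In \emph{range selection}, an update sets an entry of an array of length $n$, and a query asks for the position of the $r$-th smallest entry of a subarray. \emph{Range median} is the case where $r$ is half the length of the subarray, rounded up.

\begin{theorem}\label{thm:range}
Each of these four problems requires
\[
t_q=\Omega\left(\left(\frac{\lg n}{\lg(wt_u)}\right)^2\right),
\]
even if only the parity of the answer is returned.
\end{theorem}

For $w=\Theta(\lg n)$, all four problems can be solved with $t_u,t_q=O((\lg n/\lg\lg n)^2)$~\cite{BGJS11,HMN11}. (Stabbing reduces to counting.) Theorem~\ref{thm:range} shows that this query time is optimal for any polylogarithmic update time, as He, Munro and Nicholson~\cite{HMN11} expected for range median. For counting, range trees of fan-out $b$ give $t_u=O(b^2\log_b^2n)$ and $t_q=O(\log_b^2n)$. So the trade-off is also tight for all $\lg^3n\le t_u\le n$.

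\paragraph{Stabbing Emptiness.}
Here rectangles are inserted and deleted, and a query asks only whether the set of rectangles containing a point is empty.

\begin{theorem}\label{thm:empty}
Any data structure for 2D stabbing emptiness that never wrongly answers ``empty'' has $t_q=\Omega((\lg n/\lg(wt_u))^2)$.
\end{theorem}

This covers Las Vegas data structures, and it is tight by reduction to counting. The best earlier bound that we know of is $\Omega(\lg n/\lg(wt_u))$~\cite{AHR98,Pat11}. Our proof of this theorem does not extend to two-sided error.

\section{Organization}

Section~\ref{sec:prelim} fixes the models. Section~\ref{sec:sim} proves the simulation theorem and shows how to handle amortization. Section~\ref{sec:poly} treats polynomial evaluation as a warm-up. Section~\ref{sec:butterfly} proves a lower bound for searching in Butterfly graphs, and Section~\ref{sec:red} derives Theorems~\ref{thm:range} and~\ref{thm:empty} from it.

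\section{Preliminaries}\label{sec:prelim}

\paragraph{The cell probe model.}
A \emph{memory} is a map $M:\{0,\dots,2^w-1\}\to\{0,1\}^w$. We assume that $w\ge\lg n$ and that $n$ is sufficiently large. All state is kept in the memory, whose initial contents are fixed. Operations have free access to a common random string, and queries may write. Once the random string is fixed, the answer to a query is computed by a decision tree $\Gamma$ that reads cells of the current memory. We write $\Gamma(M)$ for its output and $P_\Gamma(M)$ for the set of addresses it reads. Boolean answers are written as $\pm1$.

\begin{definition}\label{def:am}
A data structure has \emph{amortized times} $t_u,t_q$ if every fixed sequence of at most $n$ operations, with $u$ updates and $v$ queries, takes at most $ut_u+vt_q$ probes in expectation. Each query in the sequence must be correct with probability at least $2/3$.
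\end{definition}

Throughout, $t_u$ is a positive integer and $t_q\ge1$.

\subsection{Epoch games and prediction}

We use the game $G^i_\cP$ of~\cite{LWY}. The random updates of a problem $\cP$ are grouped into epochs $\ell,\ell-1,\dots,1$, in this order of time. Alice knows all the updates. Bob knows those outside epoch $i$, together with an independent random query. They share public coins. Alice sends one message, and Bob guesses the answer. The \emph{advantage} is his success probability minus $1/2$.

For a real random variable $f$ and any random variable $V$, put
\[
\corr(f\mid V)=\bigl(\E\bigl[\E[f\mid V]^2\bigr]\bigr)^{1/2}.
\]
If $\Phi$ is a function of $V$, then $|\E[f\Phi]|\le\corr(f\mid V)\,\|\Phi\|_2$ by Cauchy--Schwarz. If $f\in\{\pm1\}$, the best advantage in guessing $f$ from $V$ is $\frac12\E|\E[f\mid V]|$. This lies between $\frac12\corr(f\mid V)^2$ and $\frac12\corr(f\mid V)$.

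\section{Optimal One-Way Simulation of Dynamic Data Structures}\label{sec:sim}

\begin{restate}[Theorem~\ref{thm:sim}]
Fix integers $a\ge2$ and $b\ge6a$, and let $\beta=(wt_u)^b$. Let $\cP$ be a dynamic boolean problem with $n$ random updates, grouped into epochs of sizes $n_i=\beta^i$ for $1\le i\le\ell$, and followed by an independent random query. Suppose that on this distribution a data structure has worst-case update time $t_u$, expected query time $t_q\le\sqrt n/(wt_u)^{2a+1}$, and error probability at most $1/3$. Then for some $i>\ell/2$, the game $G^i_\cP$ has a protocol with $O(n_i/(wt_u)^{a-1})$ bits and advantage at least
\[
\tfrac1{200}\exp\bigl(-O(t_q\lg^2(wt_u)/\lg n)\bigr).
\]
\end{restate}

Our applications need a more flexible version, which we prove first.

\begin{definition}
An \emph{epoch system} has integer parameters $L\ge2$ and $S_1,\dots,S_\ell$, with $S_1\ge L^2$ and $S_{i+1}\ge L^6S_i$. It consists of a random point $\omega$ of a finite set and the following functions of $\omega$:
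\begin{itemize}
\item memories $M,M_1,\dots,M_\ell$;
\item side information $W_1,\dots,W_\ell$, where $W_i$ determines $M_i$.
\end{itemize}
We let $\cG$ be the event that, for every $i$, the memories $M$ and $M_i$ differ in at most $S_i$ cells.
\end{definition}

Think of $M$ as the current memory, $M_i$ as the memory before epoch $i$, and $W_i$ as what Bob knows about the updates. Alice knows $\omega$.

\begin{theorem}[Simulation of an Epoch System]\label{thm:system}
Every epoch system has pairwise disjoint address sets $D_1,\dots,D_\ell$, which are functions of $\omega$, and public-coin messages $Z_i$ of $O(S_iw/L)$ bits, with the following property. Let $V_i$ consist of $W_i$, $Z_i$ and the coins. For every $f=f(\omega)\in[-1,1]$, every decision tree $\Gamma$ of depth at most $T$ with outputs in $[-1,1]$, and every $t\ge T/L^2$,
\[
\Bigl|\E\bigl[f\cdot\Gamma(M)\cdot\one[\cG]\cdot\one[|P_\Gamma(M)\cap D_i|\le t]\bigr]\Bigr|
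\le L^{3t}\Bigl(\corr(f\mid V_i)+2e^{-S_i/(6L^2)}\Bigr).
\]
\end{theorem}

The work is done by the next lemma, which is proved in Section~\ref{sec:est}.

\begin{lemma}[Estimation Lemma]\label{lem:est}
Let $L\ge2$ and $S\ge L^2$ be integers. Let $M^\circ$ be a fixed memory, and let $M$ be a random memory such that $A=\{a:M(a)\ne M^\circ(a)\}$ always has size at most $S$. Then there are:
\begin{itemize}
\item a set $H=H(M)$ of at most $6L^5S$ addresses, each of which lies in $A$ with positive probability;
\item a message $Z$ of $O(Sw/L)$ bits, computed from $M$ and public coins, which equals a failure symbol $\bot$ with probability at most $3e^{-S/(3L^2)}$.
\end{itemize}
Moreover, for every decision tree $\Gamma$ of depth at most $T$ with outputs in $[-1,1]$ and every $t\ge0$, there is a function $\Phi$ of $M$ and the coins such that
\begin{enumerate}[(i)]
\item $\E[\Phi\mid M]=\Gamma(M)\cdot\one[|P_\Gamma(M)\cap(A\cup H)|\le t]$;
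\item $\E[\Phi^2]\le L^{4t}e^{T/L^2}$;
\item $\Phi\cdot\one[Z\ne\bot]$ is a function of $Z$ and the coins.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Outside $\cG$, let every $D_i$ be empty and let $Z_i$ only say that $\cG$ failed. On $\cG$, we define $D_1,D_2,\dots$ in turn.

Let $K_i=\bigcup_{j<i}D_j$, and let $M_i^\circ$ be the memory that agrees with $M$ on $K_i$ and with $M_i$ elsewhere. Condition on $\cG$ and on the value of $Y_i=(W_i,K_i,M|_{K_i})$. This fixes $M_i^\circ$, and $M$ differs from it in at most $S_i$ cells. Apply Lemma~\ref{lem:est} to this conditional distribution of $M$. It gives sets $A_i,H_i$ and a message $Z$. Put $D_i=A_i\cup H_i$.

Under the conditioning, no address of $K_i$ can lie in $A_i$. Hence none lies in $H_i$ either, and $D_i$ is disjoint from $D_1,\dots,D_{i-1}$. Also $|D_j|\le7L^5S_j$ for every $j$, so $|K_i|\le14S_i/L$. The message $Z_i$ consists of a flag for $\cG$, the pair $(K_i,M|_{K_i})$, and $Z$. It has $O(S_iw/L)$ bits.

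Let $\Phi$ be the estimator that the lemma gives for the actual value of $Y_i$. Outside $\cG$, put $\Phi=0$ and regard $Z$ as different from $\bot$. By (i), the expectation in the theorem equals $\E[f\Phi]$. By (ii), $\|\Phi\|_2\le L^{2t}e^{t/2}\le L^{3t}$. By (iii), $\Phi\cdot\one[Z\ne\bot]$ is a function of $V_i$. Therefore
\[
|\E[f\Phi]|\le\|\Phi\|_2\,\corr(f\mid V_i)+\|\Phi\|_2\,\Pr[Z=\bot]^{1/2},
\]
which gives the claim.
\end{proof}

\begin{corollary}\label{cor:single}
Consider an epoch system with $\Pr[\cG]\ge0.99$ and $L^2\ge\ell$, and a random query $q$ independent of $\omega$, with answer $f_q(\omega)\in\{\pm1\}$. Suppose that trees $\Gamma_q$ with outputs $\pm1$ make at most $\bar t$ probes to $M$ in expectation, and that $\Pr[\Gamma_q(M)\ne f_q]\le0.4$. Put $t=200\bar t/\ell$. Then some $i>\ell/2$ satisfies
\begin{equation}\label{eq:avg}
\E|P_{\Gamma_q}(M)\cap D_i|\le2\bar t/\ell,
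\end{equation}
and for this $i$ we have $\E_q\corr(f_q\mid V_i)\ge0.17L^{-3t}-2e^{-S_i/(6L^2)}$.
\end{corollary}

\begin{proof}
The sets $D_i$ are disjoint, so~\eqref{eq:avg} follows by averaging. Let $T=100\bar t\le tL^2$, and modify each tree to output $0$ if it would need more than $T$ probes. Originally $\E[f_q\Gamma_q(M)]\ge0.2$. Each of the following events has probability at most $0.01$: the query needs more than $T$ probes; it reads more than $t$ cells of $D_i$; the event $\cG$ fails. So the expectation in Theorem~\ref{thm:system}, averaged over $q$, is at least $0.17$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
By Markov's inequality, we can fix the random string so that the error is at most $0.4$ and the expected query time is at most $\bar t=10t_q$. Let $\omega$ be the update sequence, $M$ the final memory, $M_i$ the memory before epoch $i$, and $W_i$ the updates outside epoch $i$. With $L=(wt_u)^a$ and $S_i=2t_u\beta^i$, this is an epoch system in which $\cG$ always holds. The messages have the stated length.

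Apply Corollary~\ref{cor:single}. For $i>\ell/2$ we have $S_i\ge\sqrt n$, so $S_i/L^2\ge t_qwt_u$. On the other hand, $t\lg L=O(t_q\lg(wt_u))$. Hence $\E_q\corr(f_q\mid V_i)\ge0.1L^{-3t}$, and Bob's advantage is at least $L^{-6t}/200$. Finally, $\ell=\Theta(\lg n/\lg(wt_u))$.
\end{proof}

\subsection{Proof of the Estimation Lemma}\label{sec:est}

Put $p=L^{-2}$. The public coins are two independent address sets $C_0$ and $C_1$. Each contains every address independently with probability $p$. Let $F_0=A\cap C_0$ and $F_1=A\cap C_1$. We call $\sigma=(F_0,M|_{F_0},F_1)$ the \emph{sketch}.

\paragraph{Lists.}
For each address $a$, define
\[
\pi_a=\Pr\bigl[a\in F_1\ \big|\ F_0,\ M|_{F_0},\ F_1\cap[0,a)\bigr],
\qquad
\List(\sigma)=\{a:\pi_a>p^3\}.
\]
The probability is over $M$ and the coins, so $\List(\cdot)$ is a fixed function on the sketches that can occur. Whether $a$ is listed depends only on $F_0$, $M|_{F_0}$ and $F_1\cap[0,a)$. A listed address lies in $A$ with positive probability.

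Call a sketch \emph{short} if $|F_0|,|F_1|\le2pS$ and $|\List(\sigma)|\le6S/p^2$. By the Chernoff bound, each of $|F_0|$ and $|F_1|$ exceeds $2pS$ with probability at most $e^{-pS/3}$. Under the conditioning that defines $\pi_a$, the expectation of $2^{-\one[a\in F_1]}$ is $1-\pi_a/2\le e^{-\pi_a/2}$. Revealing $F_1$ in increasing order therefore gives
\[
\E\Bigl[2^{-|F_1|}\exp\Bigl(\tfrac12\sum_a\pi_a\Bigr)\Bigr]\le1.
\]
If $|F_1|\le2pS$ and $|\List(\sigma)|>6S/p^2$, then the quantity in brackets exceeds $e^{(3-2\ln2)pS}>e^{pS}$. So this happens with probability at most $e^{-pS}$. In total, the sketch fails to be short with probability at most $3e^{-pS/3}$.

\paragraph{The cover.}
Start with $H=\emptyset$. As long as there is a short sketch $\sigma'$ with
\[
|(A\cap\List(\sigma'))\setminus H|\ge S/L,
\]
take the first one in a fixed order and add $\List(\sigma')$ to $H$. Here $\sigma'$ ranges over all short sketches that can occur, whether or not they are consistent with the actual $M$. Thus $H$ depends on $M$ but not on the coins.

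Each step covers at least $S/L$ new elements of $A$, so there are at most $L$ steps. Hence $|H|\le L\cdot6S/p^2=6L^5S$. At the end, every short sketch $\sigma'$ has $|(A\cap\List(\sigma'))\setminus H|<S/L$.

\paragraph{The message.}
If the actual sketch $\sigma$ is not short, let $Z=\bot$. Otherwise $Z$ consists of $\sigma$, the at most $L$ sketches that built $H$, and the set $(A\cap\List(\sigma))\setminus H$. A short sketch takes $O(pSw)$ bits, so the length is $O(LpSw+Sw/L)=O(Sw/L)$.

\paragraph{The estimator.}
Let $M'$ agree with $M$ on $F_0$ and with $M^\circ$ elsewhere. Let $P=P_\Gamma(M')$ and $m=|P\cap(H\cup F_0)|$. Define
\[
\psi_a=\begin{cases}
1-\one[a\in A]&\text{if }a\in\List(\sigma),\\
1-\one[a\in F_1]/p&\text{otherwise,}
\end{cases}
\]
and
\[
\Phi=\Gamma(M')\cdot\one[P\cap H\subseteq C_0]\cdot\one[m\le t]\cdot p^{-m}\prod_{a\in P\setminus(H\cup F_0)}\psi_a .
\]
If $Z\ne\bot$, then $Z$ determines $M'$, $H$, $\List(\sigma)$, and $\psi_a$ for every $a\notin H$. This proves (iii).

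\paragraph{The mean.}
Fix $M$ and $C_0$, and reveal $C_1$ in increasing order. Just before address $a$ is revealed, all earlier factors are known, and so is the case that applies to $\psi_a$. In either case, the conditional expectation of $\psi_a$ is $1-\one[a\in A]$. So the product has expectation $\one[P\cap A\subseteq H\cup F_0]$. Combining this with the condition $P\cap H\subseteq C_0$ gives
\[
\E[\Phi\mid M,C_0]=\Gamma(M')\cdot\one[m\le t]\cdot p^{-m}\cdot\one[P\cap(A\cup H)\subseteq C_0].
\]
Let $P^*=P_\Gamma(M)$ and $m^*=|P^*\cap(A\cup H)|$. The memories $M$ and $M'$ differ only on $A\setminus C_0$, so the two runs of $\Gamma$ coincide until they first read an address in that set. Hence
\[
P\cap(A\cup H)\subseteq C_0\iff P^*\cap(A\cup H)\subseteq C_0 .
\]
When this holds, the runs are identical, $\Gamma(M')=\Gamma(M)$ and $m=m^*$. Given $M$, the event on the right has probability exactly $p^{m^*}$. This proves (i).

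\paragraph{The second moment.}
Let $\chi_a=p^{-2}$ if $a\in F_1\setminus\List(\sigma)$, and $\chi_a=1$ otherwise. Then $\psi_a^2\le\chi_a$ and $\chi_a\ge1$, so
\[
\Phi^2\le p^{-2t}\prod_{a\in P}\chi_a .
\]
The right side does not involve $H$. This time we condition only on $(F_0,M|_{F_0})$, which fixes $P$, and we reveal $F_1$ in increasing order. If $a$ is listed, then $\chi_a=1$. If not, the conditional expectation of $\chi_a$ is at most $1+\pi_a/p^2\le1+p$. Since $|P|\le T$, we get $\E[\Phi^2]\le p^{-2t}(1+p)^T\le L^{4t}e^{T/L^2}$. This proves (ii) and the lemma. \qed

\subsection{Amortization}

We place the epochs backward from a random query. This averaging goes back to~\cite{FS89}; see also~\cite{WY16,Ko26c}.

Let $N=\lfloor n/(10t_u)\rfloor$. We consider random sequences that start with at most $N$ set-up updates and continue with $N$ \emph{rounds}. A round consists of at most four updates followed by $t_u$ queries. The queries are drawn independently from one distribution, and independently of the updates. Such a sequence has at most $n$ operations.

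Given $n_1<\dots<n_\ell\le N/100$, choose one query $q$ uniformly among those in rounds after $n_\ell$. Let $\tau$ be its round, and let $\omega$ consist of its position and all random choices made before it. Then $q$ is independent of $\omega$. Let $M$ be the memory just before $q$, and $M_i$ the memory at the end of round $\tau-n_i$.

\begin{lemma}\label{lem:am}
For a data structure with amortized times $t_u,t_q$, the random string can be fixed so that the following hold. The chosen query errs with probability at most $0.4$ and makes at most $61t_q$ probes in expectation. With probability at least $0.99$, for every $i$, the memories $M$ and $M_i$ differ in at most $6100\,\ell n_it_ut_q$ cells.
\end{lemma}

\begin{proof}
The expected total cost is at most $5Nt_u+Nt_ut_q\le6Nt_ut_q$, and the expected fraction of wrong answers is at most $1/3$. By Markov's inequality, for some random string these expectations are at most $60Nt_ut_q$ and $0.39$. The chosen query is uniform among at least $0.99Nt_u$ of the $Nt_u$ queries, which gives the first two claims.

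A given round belongs to the window $(\tau-n_i,\tau]$ for at most $n_i$ values of $\tau$. So the window costs at most $61n_it_ut_q$ probes in expectation. The last claim follows from Markov's inequality and a union bound.
\end{proof}

\section{Boolean Polynomial Evaluation}\label{sec:poly}

We prove Theorem~\ref{thm:poly}. Put $\Lambda=dwt_u$. We may assume that $t_q\le d\lg n\le\Lambda$. Let $L=\Lambda^6$ and $m_i=L^{6i}$, and let $\ell$ be maximal with $m_\ell\le\sqrt n$. Then $\ell=\Theta(\lg n/\lg\Lambda)$.

The rounds congruent to $i$ modulo $\ell$ cycle through the lowest $m_i$ coefficients. Each such round adds a fresh uniform field element to its coefficient. Queries are uniform field elements.

Apply Lemma~\ref{lem:am} with $n_i=\ell m_i$. In the last $n_i$ rounds, those congruent to $i$ add exactly one element to each of the lowest $m_i$ coefficients. Let $W_i$ be all of $\omega$ except these $m_i$ elements; it determines $M_i$. With $S_i=\Lambda^4m_i\ge6100\,\ell n_it_ut_q$, we obtain an epoch system with $\Pr[\cG]\ge0.99$. Its messages have $O(m_i/\Lambda)\le m_i/2$ bits.

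Given $W_i$, the polynomial is a known one plus a uniformly random polynomial of degree less than $m_i$. So the answers $f_q$ are $m_i$-wise independent uniform signs. We use the following form of the moment argument in~\cite{LWY}.

\begin{lemma}\label{lem:moment}
Let $(f_q)_{q\in Q}$ be $m$-wise independent uniform signs, where $m\ge2$, and let $Z$ take at most $2^{m/2}$ values. Then $\E_q\corr(f_q\mid Z)^2\le2\sqrt{m/|Q|}$ for uniform $q\in Q$.
\end{lemma}

Conditioning on $W_i$ and the coins, and using $m_i\le2^{d/4}$, we get $\E_q\corr(f_q\mid V_i)\le2^{1-3d/16}$ for every $i$. Now apply Corollary~\ref{cor:single} with $\bar t=61t_q$. Here $t=O(\Lambda)$ and $S_i/L^2\ge L^4$, so the error term is negligible and $0.1L^{-3t}\le2^{1-3d/16}$. Thus $t=\Omega(d/\lg\Lambda)$, and $t_q=\Omega(t\ell)=\Omega(d\lg n/\lg^2\Lambda)$.

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
For each value $\zeta$ of $Z$, let $h_\zeta(q)\in\{\pm1\}$ be the sign of $\E[f_q\mid Z=\zeta]$, and put $X_\zeta=\E_q[h_\zeta(q)f_q]$. The quantity to be bounded is at most $\E_q\E|\E[f_q\mid Z]|=\E X_Z$.

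Let $k$ be the largest even integer with $k\le m$. In the expansion of $\E X_\zeta^k$, only the tuples in which every query occurs an even number of times contribute. There are at most $(k|Q|)^{k/2}$ of these, so $\E X_\zeta^k\le(k/|Q|)^{k/2}$. Hence
\[
\E X_Z\le\Bigl(\sum_\zeta\E X_\zeta^k\Bigr)^{1/k}\le2^{m/(2k)}\sqrt{k/|Q|}\le2\sqrt{m/|Q|}.\qedhere
\]
\end{proof}

\section{Lower Bounds for Searching in Butterfly Graphs}\label{sec:butterfly}

The link between Butterfly graphs and rectangles is due to P\v{a}tra\c{s}cu~\cite{Pat11}. The dynamic version, with one graph per epoch, is from~\cite{LWY}. We describe it directly in terms of rectangles.

\subsection{Parity and Emptiness Searching}

Put
\[
\Lambda=wt_u,\qquad L=\Lambda^{50},\qquad B=L^2=\Lambda^{100},\qquad d_i=3i .
\]
Let $\ell$ be maximal with $B^{3\ell+1}\le n^{1/4}$. We may assume that $\ell\ge1$, since otherwise the bounds we want are $t_q=\Omega(1)$. Then $\ell=\Theta(\lg n/\lg\Lambda)$, $\ell\le w$ and $N\ge\sqrt n$.

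Let $R=B^{3\ell}$. We write both coordinates of a point $(x,y)\in\{0,\dots,R-1\}^2$ in base $B$, with the most significant digit first. For $1\le i\le\ell$ and $1\le j\le d_i$, a \emph{box} of family $i$ and level $j$ is the rectangle obtained by prescribing the digits $x_1,\dots,x_j$ and $y_1,\dots,y_{d_i+1-j}$. Let $E_i$ be the set of boxes of family $i$, so $|E_i|=d_iB^{d_i+1}$. Every point lies in one box of each family and level. The total is $\Delta=\sum_id_i\le3\ell^2$ boxes.

The boxes of a family with $d_i=d$ are the edges of a Butterfly graph. Its layer $j$, for $0\le j\le d$, has the vertices $(x_1\dots x_j;\,y_1\dots y_{d-j})$. A box of level $j$ is the edge
\[
(x_1\dots x_{j-1};\,y_1\dots y_{d+1-j})\ \longrightarrow\ (x_1\dots x_j;\,y_1\dots y_{d-j}).
\]
The boxes containing a point form the path from the source $y_1\dots y_d$ to the sink $x_1\dots x_d$.

Each box $b$ carries a bit $z_b$, initially $0$. For a point $q$, let $c(q)=\sum_{b\ni q}z_b$, summed over all families.

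\begin{definition}
A problem \emph{encodes parity searching} if the following hold. After a fixed set-up of at most $\sqrt n$ updates, each of up to $N$ bit changes can be carried out by at most four updates, which may depend on the history. For each point $q$ there is a fixed query whose answer determines $c(q)\bmod2$ by a fixed rule. The problem \emph{encodes emptiness searching} if the answer determines instead whether $c(q)=0$.
\end{definition}

\begin{theorem}\label{thm:butterfly}
A data structure with amortized times $t_u,t_q$ for a problem that encodes parity searching has $t_q=\Omega(\ell^2)$. The same holds for emptiness searching, if the data structure never wrongly reports $c(q)=0$.
\end{theorem}

\subsection{The Lower Bound}

We may assume that $t_q\le\ell^2$.

\paragraph{Hard Distribution.}
Let $\rho=1/2$ for parity and $\rho=1/(100\Delta)$ for emptiness. The rounds congruent to $i$ modulo $\ell$ cycle through $E_i$. Each round resamples the bit of its box, making it $1$ with probability $\rho$, and performs the updates if the bit changes. Queries are uniform points.

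Apply Lemma~\ref{lem:am} with $n_i=\ell|E_i|$. The last $n_i$ rounds resample each box of $E_i$ exactly once. Let $W_i$ be all of $\omega$ except these samples. It determines $M_i$ and the current bits of the other families, and it is independent of the current bits of $E_i$. Put
\[
S_i=\Lambda^6B^{d_i+1}\ \ge\ 18300\,\ell^5t_uB^{d_i+1}\ \ge\ 6100\,\ell n_it_ut_q .
\]
Since $S_{i+1}=L^6S_i$, this is an epoch system with $\Pr[\cG]\ge0.99$.

Let $\bar t=61t_q$. As the sets $D_i$ are disjoint, we can fix an $i>\ell/2$ that satisfies~\eqref{eq:avg}. Write $d=d_i$ and $k=B^d$. Then $S_i/L^2=\Lambda^6k$, and $Z_i$ has $O(\Lambda^7k\sqrt B)\le kB^{0.6}$ bits.

\subsubsection{Meta Queries}

As in~\cite{Pat11,LWY}, we ask many queries whose paths are disjoint. In the Butterfly of family $i$, the edges of level $j$ that share $(x_1\dots x_{j-1};\,y_1\dots y_{d-j})$ form a copy of $K_{B,B}$. Choose a uniform perfect matching in each copy, independently of each other and of $\omega$. The matchings form $k$ vertex-disjoint paths, one from each source $v$.

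The path from $v$ prescribes the first $d$ digits of both coordinates of a point. Choose the remaining digits uniformly, and call the point $q_v$. Along the path from a fixed source, each new digit is uniform. So if $v$ is uniform, then $q_v$ is a uniform point.

Run each of the $k$ queries on the memory $M$, discarding its writes. Put $T=100k\bar t$ and $t=200k\bar t/\ell$, and note that $t\ge T/L^2$. Let $\cE$ be the event that $\cG$ holds, the queries make at most $T$ probes in total, and they read at most $t$ cells of $D_i$ in total. By~\eqref{eq:avg} and Markov's inequality, $\Pr[\cE]\ge0.97$.

For $b\in E_i$, let $\xi_b=(-1)^{z_b}$ for parity and $\xi_b=\rho-z_b$ for emptiness. These variables are independent, have mean zero, and lie in $[-1,1]$. Write $\xi_J=\prod_{b\in J}\xi_b$. For a set $I$ of sources, let $J(I)$ be the set of edges on the paths from $I$.

\begin{lemma}\label{lem:low}
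Fix a set $I$ of at least $k/2000$ sources, and let $m=|I|d$. Then, averaging over the meta query, $\E\corr(\xi_{J(I)}\mid V_i)\le\Lambda^{-10m}$.
\end{lemma}

We prove this below. It has the following consequence. Let $\phi\in[-1,1]$ be any function of the $k$ reported answers, and let $\eta\in\{\pm1\}$ be any function of $W_i$ and the meta query. For each meta query, apply Theorem~\ref{thm:system} to $f=\eta\,\xi_{J(I)}$ and to the tree that runs all $k$ queries and outputs $\phi$. This tree outputs $0$ if it would need more than $T$ probes. Since $10m\ln\Lambda\le k\ln n\le k\Lambda$, the error term $2e^{-\Lambda^6k/6}$ is at most $\Lambda^{-10m}$. Averaging over the meta query gives
\begin{equation}\label{eq:key}
\bigl|\E\bigl[\eta\,\xi_{J(I)}\cdot\phi\cdot\one[\cE]\bigr]\bigr|\le2L^{3t}\Lambda^{-10m}.
\end{equation}
In both cases of the theorem, we will choose $I$, $\phi$ and $\eta$ so that the left side is at least $0.1\cdot2^{-k}\Lambda^{-3m}$. Then
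\[
150\,t\lg\Lambda\ge7m\lg\Lambda-k-5 .
\]
Since $m\ge kd/2000$ and $\Lambda$ is large, this gives $t=\Omega(kd)=\Omega(k\ell)$. As $t=O(kt_q/\ell)$, we conclude that $t_q=\Omega(\ell^2)$.

\paragraph{Parity.}
Let $\alpha_v=1$ if the reported answer to $q_v$ is correct, and $\alpha_v=-1$ otherwise. The expected number of errors is at most $0.4k$. So with probability at least $1/9-0.03>0.08$, the event $\cE$ holds and there are at most $0.45k$ errors. In that case
\[
\prod_v(1+\alpha_v/10)\ge(1.1^{0.55}\,0.9^{0.45})^k\ge e^{0.005k}.
\]
The product is always positive. Expanding it gives
\[
\sum_I10^{-|I|}\,\E\Bigl[\one[\cE]\prod_{v\in I}\alpha_v\Bigr]\ge0.08\,e^{0.005k}.
\]
The sets with $|I|<k/2000$ contribute at most $100^{k/2000}\sum_I1000^{-|I|}\le e^{0.004k}$. The other sets therefore contribute at least $1$. So one of them has $\E[\one[\cE]\prod_{v\in I}\alpha_v]\ge2^{-k}$.

For this $I$, let $\phi$ be the product of the reported signs over $I$. The product of the correct signs is $\eta\,\xi_{J(I)}$, where $\eta$ accounts for the other families. Thus $\eta\,\xi_{J(I)}\phi=\prod_{v\in I}\alpha_v$, and the left side of~\eqref{eq:key} is at least $2^{-k}$.

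\paragraph{Emptiness.}
A uniform point has $c(q)=0$ with probability at least $0.99$. So the expected number of queries $q_v$ that are not reported empty is at most $0.41k$. With probability at least $0.18-0.03=0.15$, the event $\cE$ holds and at least $k/2$ queries are reported empty. Hence there is a fixed $I$ with $|I|\ge k/2$ such that, with probability at least $0.15\cdot2^{-k}$, the event $\cE$ holds and all queries of $I$ are reported empty.

Let $\phi$ be the indicator that all queries of $I$ are reported empty, and let $\eta=1$. These reports are never wrong, so $\phi=1$ forces $\xi_{J(I)}=\rho^m$. Since $\rho\ge\Lambda^{-3}$, the left side of~\eqref{eq:key} is at least $0.15\cdot2^{-k}\Lambda^{-3m}$.

This proves Theorem~\ref{thm:butterfly}, given Lemma~\ref{lem:low}.

\subsubsection{Low Advantage on Meta Queries}

The bound in~\cite{LWY} decays by a constant factor per edge of the meta query. We need a factor $B^{-\Omega(1)}$ per edge, which saves the last $\lg\lg n$. We get it from a standard use of hypercontractivity in one-way communication (compare~\cite{GKKRW07,BRW08}).

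\begin{lemma}\label{lem:level}
Let $\xi_b$ be finitely many independent mean-zero variables in $[-1,1]$, and let $Z$ be a function of them with at most $2^s$ values. For every $m$ and $0<\gamma\le1$,
\[
\sum_{|J|=m}\corr(\xi_J\mid Z)^2\le\gamma^{-m}4^{\gamma s}.
\]
\end{lemma}

\begin{proof}
Given $\xi$, draw independent signs $\epsilon_b$ with means $\xi_b$. Then $\epsilon$ is uniform, and $\E[\xi_J\mid Z]=\E[\epsilon_J\mid Z]$. For a value $\zeta$ of probability $\mu_\zeta>0$, let $g(\epsilon)=\Pr[Z=\zeta\mid\epsilon]/\mu_\zeta$. Its Fourier coefficients are $\hat g(J)=\E[\epsilon_J\mid Z=\zeta]$.

The Bonami--Beckner inequality (see~\cite[Chapter~9]{OD14}) states that $\sum_J\gamma^{|J|}\hat g(J)^2\le\|g\|_{1+\gamma}^2$. Since $0\le g\le1/\mu_\zeta$ and $\E g=1$, the right side is at most $\mu_\zeta^{-\theta}$, where $\theta=2\gamma/(1+\gamma)\le1$. Now average over $\zeta$. By concavity, $\sum_\zeta\mu_\zeta^{1-\theta}\le2^{\theta s}\le4^{\gamma s}$.
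\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:low}]
The paths are disjoint, so $|J(I)|=m$. A uniform perfect matching of $K_{B,B}$ contains $u$ given edges with probability at most $(B-u)!/B!\le(e/B)^u$. So $J(I)$ equals any given set with probability at most $(e/B)^m$.

Condition on $W_i$ and the coins. Then $Z_i$ is a function of $\xi$, and it has at most $kB^{0.6}\le mB^{3/4}$ bits. Lemma~\ref{lem:level} with $\gamma=B^{-3/4}$ gives
\[
\E\corr(\xi_{J(I)}\mid V_i)^2\le(e/B)^m\cdot B^{3m/4}\,4^m\le B^{-m/5}=\Lambda^{-20m}.
\]
The lemma follows by Jensen's inequality.
\end{proof}

\section{Reductions}\label{sec:red}

It remains to check that each problem encodes parity or emptiness searching. The constructions follow~\cite{Pat11,LWY,JL11}. We include them to verify that a bit change costs at most four updates.

Write a box as $[x',x'')\times[y',y'')$. Call its corners $(x',y')$ and $(x'',y'')$ \emph{positive}, and the other two \emph{negative}. For a point $q=(x,y)$, the number of dominated positive corners minus the number of dominated negative corners is
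\begin{equation}\label{eq:corners}
(\one[x\ge x']-\one[x\ge x''])\,(\one[y\ge y']-\one[y\ge y''])=\one[q\text{ lies in the box}].
\end{equation}

\subsection{2D Range Parity and 2D Rectangle Stabbing}

Replace each point of $\{0,\dots,R\}^2$ by a square block of side $\lceil\sqrt n\rceil$. The blocks fit in $[n]\times[n]$, because $R\le n^{1/4}$. A query $q$ is asked at the top right point of its block.

For range parity, whenever a bit changes, insert an unused point into the block of each corner of its box. The number of times a box has changed is congruent to $z_b$ modulo $2$. By~\eqref{eq:corners}, the number of dominated points is congruent to $c(q)$.

For stabbing parity, insert instead a rectangle from an unused point in the block of $(x',y')$ to the top right point of the block of $(x''-1,y''-1)$. It contains the query point exactly when the box contains $q$.

For stabbing emptiness, use the original grid, and keep the box $b$ in the data structure exactly when $z_b=1$. With Theorem~\ref{thm:butterfly}, this proves Theorem~\ref{thm:empty} and the first two cases of Theorem~\ref{thm:range}.

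\subsection{Range Selection and Range Median}

Call the positive corners of $b$ \emph{active} when $z_b=1$, and its negative corners active when $z_b=0$. Let $\kappa(q)$ be the number of negative corners, over all boxes, that $q$ dominates. It does not depend on the bits. By~\eqref{eq:corners}, $q$ dominates exactly $\kappa(q)+c(q)$ active corners, and $0\le c(q)\le\Delta$.

The array begins with a fixed \emph{ruler}. It holds the values $(\Delta+2)y+j+1$, for $0\le y<R$ and $1\le j\le\Delta+1$, in increasing order. Then comes one entry for each corner of each box, sorted by $x$-coordinate. An active corner with second coordinate $y$ has value $(\Delta+2)y+1$. An inactive corner has value $(\Delta+2)R+1$. A bit change modifies four entries. The number of entries used is $h=O(\Delta n^{1/4})$.

For $q=(x,y)$, consider the prefix made of the ruler and the corners with first coordinate at most $x$. Exactly $(\Delta+1)y+\kappa(q)+c(q)$ of its entries are at most $(\Delta+2)y+1$. The next $\Delta+1$ entries in sorted order are the ruler entries $(y,1),\dots,(y,\Delta+1)$. So the entry of rank
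\[
r=(\Delta+1)(y+1)+\kappa(q)
\]
is the ruler entry $(y,\Delta+1-c(q))$. The parity of its position determines $c(q)\bmod2$.

For range median, put in front of this array $2h$ zeros, followed by $h$ entries larger than all others. Suppose that we want rank $r$ in a prefix of length $u\le h$ of the original array. Extend the range to the left so that it includes the $h$ large entries and $h+u-2r$ zeros. This number of zeros lies between $0$ and $2h$. The range has length $2(h+u-r)$, so its median has rank $(h+u-2r)+r$. This is the entry we want.

In both cases the set-up takes at most $4h\le\sqrt n$ updates. This completes the proof of Theorem~\ref{thm:range}.

\appendix

\section{Tightness of the Simulation Theorem}\label{app:tight}

The example is the XOR random access code problem of~\cite{BRW08}, with one copy per epoch. Epoch $i$ fills its own array with $n_i$ uniform bits, one per update. A query names a uniform $k$-subset of each array with $i>\ell/2$, and asks for the XOR of all the named bits. Storing the arrays gives $t_u=1$ and $t_q=k\lceil\ell/2\rceil$.

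Consider a protocol for an epoch $i>\ell/2$ with $s=n_i/K$ bits, where $k\le s$. Condition on the other epochs and the coins, and apply Lemma~\ref{lem:level} with $\gamma=k/s$. If $V$ is Bob's view, then
\[
\E_q\corr(f_q\mid V)^2\le\binom{n_i}{k}^{-1}(s/k)^k\,4^k\le(4/K)^k .
\]
So the advantage is at most $(4/K)^{k/2}$. With the parameters of Theorem~\ref{thm:sim}, we have $K=\Theta(w^{a-1})$ and $\ell=\Theta(\lg n/\lg w)$. The advantage is then at most $\exp(-\Omega(t_q\lg^2(wt_u)/\lg n))$, which matches the theorem.

\end{document}
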